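\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\ub}{\underline u}
\newcommand{\lin}{\mathrm{lin}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Shock--turbulence interaction]{Shock--turbulence interaction for the compressible Euler equations: optimal range of existence and validity of linear interaction analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a uniformly stable planar shock crossed by a patch of turbulence of amplitude $\epsilon$, which is $L$ eddies wide. The turbulence is a stationary Gaussian field whose spectrum decays exponentially and is otherwise arbitrary. If $\epsilon L\sqrt{\log L}$ is small, we prove that with high probability the nonlinear problem has a solution with a single regular shock during the whole crossing, and that this solution is described by Ribner's linear interaction analysis. For analytic periodic or almost periodic fields it suffices that $\epsilon L$ be small. Both conditions are optimal. The critical angle of incidence is allowed, and there is no assumption on resonances or small divisors. The results cover all shocks of a polytropic gas in two or more space dimensions.
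\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with a planar shock wave crossed by a weak, statistically homogeneous disturbance. The disturbance has amplitude $\epsilon$ and eddies of size one. It fills a region of diameter $L\gg1$, so the crossing lasts a time of order $L$. Since Ribner \cite{R1,R2} and Moore \cite{Mo}, the flow behind the shock is computed by \emph{linear interaction analysis}: each plane wave of the disturbance is transmitted through the linearized shock, and the results are summed. This theory has been compared extensively with simulations \cite{ZHB,LLM,RL}. To our knowledge it has remained open whether it follows from the Euler equations, and even whether the shock survives the crossing, for any $\epsilon$ and $L$ close to the nonlinear threshold. We answer both questions for Gaussian fields when $\epsilon L\sqrt{\log L}\le c$, and for analytic almost periodic fields when $\epsilon L\le c$. Neither range can be enlarged, except for the value of $c$.

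The local theory of multidimensional shocks is due to Majda \cite{Ma}, see also \cite{Me2,BS}. It rests on Sobolev norms, which are here of size $\epsilon L^{d/2}$, and it leads to the much stronger condition $\epsilon L^{1+d/2}\le c$. The long time results of \cite{Go,GR} concern decaying perturbations in irrotational models, and \cite{Yu} concerns viscous shocks. The regime $\epsilon L\sim1$ is that of weakly nonlinear geometric optics. Oscillatory shocks were constructed in this regime by Williams \cite{W2,W4}, see also \cite{CGW}, and \cite{He} for fixed boundaries. In these works the oscillations on the boundary are harmonics of one frequency, which must not be glancing. Glancing frequencies were treated for semilinear problems in \cite{W1,W3}. For quasilinear problems with a fixed boundary and finitely many frequencies, Kilque \cite{Ki} constructs the leading profile, under assumptions on glancing, small divisors and resonances.

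Turbulence lies outside these frameworks. An isotropic spectrum is continuous, it contains resonances of all kinds, and it contains the \emph{critical angle}, at which the transmitted sound is glancing. Even periodic initial data produce an infinitely generated group of frequencies on the shock.

Our starting point is the method of \cite{Ki}. The system is multiplied by the inverse of its normal matrix and read as a propagation problem in the normal variable $x_d$. Only tangential derivatives then enter the nonlinear terms, and norms are taken uniformly in $x_d$. This works because the decomposition of the stable subspace into modes stays bounded near glancing points of order two, a fact stated in \cite{W1} and proved in \cite{Ki}. The spectral projectors of the whole space do blow up there, which is one reason for the small divisor assumption of \cite{Ki}. We show that, at complex time frequencies, the decay length of the modes exactly compensates this blow-up. The resulting estimate, Proposition \ref{p:res}, is uniform in all frequencies.

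The proof has three parts. We first expand the solution in powers of the amplitudes of the incident plane waves. The coefficients are measured in Wiener algebras, as in \cite{JMR,W1}. Each coefficient has its own Laplace parameter, proportional to the sum of the frequencies involved, which removes the loss of derivatives. This is a form of the Cauchy--Kovalevskaya argument \cite{Ni}. We then sum the expansion up to order $\log L$, using Gaussian moments. Truncated expansions with Gaussian data are familiar in wave turbulence, see \cite{DH}, and \cite{dS} for incompressible fluids. We finally correct the approximate solution by the method of Gu\`es \cite{Gu}, which was adapted to shocks in \cite{W2}.

Section 2 states the problem and the assumptions, with gas dynamics as an example. Section 3 describes the incident fields and the norms, and Section 4 contains the results. The formal expansion is estimated in Section 5, and the exact solution is constructed in Section 6. Two proofs are postponed to the appendix.

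The letter $C$ stands for a constant that may change from line to line. It never depends on $\epsilon$, on $L$, or on the incident field.

\section{Notations and assumptions}

\subsection{Presentation of the problem}

Let $d\ge2$. We write $z=(t,x)$, $x=(y,x_d)\in\R^{d-1}\times\R$, $z'=(t,y)$ and $\partial_0=\partial_t$. The dual variables of $t$ and $x$ are $\tau$ and $k=(\eta,\xi)$. We consider a system of $N$ conservation laws
\[
\sum_{j=0}^d\partial_jf_j(u)=0,
\]
where the $f_j$ are real analytic near two states $\ub^\pm$ and $f_0'$ is invertible. We set $A_j=(f_0')^{-1}f_j'$ and $A(u,k)=\sum_{j=1}^dk_jA_j(u)$.

\begin{assumption}[Shock with supersonic inflow]\label{a:1}
We have $f_d(\ub^+)=f_d(\ub^-)$. The matrix $A_d(\ub^-)$ has $N$ positive eigenvalues. The matrix $A_d(\ub^+)$ has $N-1$ positive eigenvalues and a negative one.
\end{assumption}

The initial state is $\ub^+$ for $x_d>0$ and $\ub^-+\epsilon\chi(x/L)w(x)$ for $x_d<0$. Here $w$ is the incident field and $\chi\in C_c^\infty(\{x_d<0\})$ is a fixed real envelope. We look for a solution with a shock on $x_d=\phi(z')$, and write
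\[
u(z',x_d+\phi(z'))=\ub^-+V(z)\quad(x_d<0),\qquad u(z',x_d+\phi(z'))=\ub^++U(z)\quad(x_d>0).
\]
Let $W$ stand for $V$ or $U$ according to the side, and put $\psi=\nabla_{z'}\phi$ and $\W=(V,U,\psi)$. The problem becomes
\begin{equation}\label{e:sys}
\left\{\begin{array}{ll}
\partial_dW+\sum_{j=0}^{d-1}\tilde A_j(W,\psi)\,\partial_jW=0&\text{for }\pm x_d>0,\\[4pt]
b\psi-M^+U+M^-V=q(\W)&\text{for }x_d=0,\\[4pt]
V=\epsilon\chi(x/L)w(x),\quad U=0,\quad\phi=0&\text{for }t=0.
\end{array}\right.
\end{equation}
Here $\tilde A_j=(A_d-\sum_{i<d}\psi_iA_i)^{-1}A_j$, evaluated at $\ub^\pm+W$. The second line is the Rankine--Hugoniot condition, with
\[
b\psi=\sum_{j=0}^{d-1}\psi_j\big(f_j(\ub^+)-f_j(\ub^-)\big),\qquad M^\pm=f_d'(\ub^\pm),
\]
and with a function $q$ that is analytic and vanishes to second order at $0$.

\subsection{Hyperbolicity and glancing frequencies}

\begin{assumption}[Hyperbolicity]\label{a:2}
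Near $\ub^\pm$ the system has a smooth Friedrichs symmetrizer, and the eigenvalues of $A(u,k)$, $k\ne0$, have constant multiplicities.
\end{assumption}

The distinct eigenvalues of $A(\ub^\pm,k)$ are denoted by $-\tau_l^\pm(k)$, and the spectral projectors by $\pi_l^\pm(k)$. They are analytic for $k\neq0$, and the projectors are bounded. We fix $c_*\ge1$ such that the spectral radius of $A(u,k)$ is at most $c_*|k|$ for $u$ near $\ub^-$.

\begin{assumption}[Glancing of order two]\label{a:3}
If $k\ne0$ and $\partial_\xi\tau_l^+(k)=0$, then $\partial_\xi^2\tau_l^+(k)\ne0$.
\end{assumption}

\subsection{The uniform stability condition and preliminary results}

For $\zeta=(\sigma,\eta)$ with $\sigma=\tau-i\gamma$ and $\gamma\ge0$, let
\[
\A(\zeta)=-iA_d(\ub^+)^{-1}\big(\sigma+A(\ub^+,(\eta,0))\big).
\]
If $\gamma>0$, this matrix has no imaginary eigenvalue and its stable subspace $E_-(\zeta)$ has dimension $N-1$. The subspace extends continuously to $\gamma=0$, $\zeta\ne0$, see \cite{Me1,BS}.

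\begin{assumption}[Uniform stability]\label{a:4}
There is $C$ such that $|\zeta||\varphi|+|Y|\le C|i\varphi\,b\zeta-M^+Y|$ for all $\gamma>0$, $\varphi\in\C$ and $Y\in E_-(\zeta)$.
\end{assumption}

\begin{example}\label{ex}
Consider a polytropic gas with adiabatic exponent $\Gamma>1$, sound speed $\mathsf c$, velocity $\mathbf v$ and entropy $S$. We use the variables $u=(2\mathsf c/(\Gamma-1),\mathbf v,S)$. A steady compressive shock has normal velocities $v^->\mathsf c^-$ and $0<v^+<\mathsf c^+$, so Assumption \ref{a:1} holds. Assumption \ref{a:2} is classical, and all these shocks are uniformly stable \cite{Ma}, \cite[Chapter 15]{BS}.

Downstream, the functions $\tau_l^+$ are $-v^+\xi$ and $-v^+\xi\pm\mathsf c^+|k|$. Only the last two can have a vanishing $\xi$-derivative. At such a point $\eta\ne0$, and the second derivative is $\pm\mathsf c^+|\eta|^2/|k|^3\ne0$. Thus Assumption \ref{a:3} holds. An incident wave of vorticity or entropy has $\tau=-v^-\xi$. It produces glancing sound when $(v^-\xi)^2=((\mathsf c^+)^2-(v^+)^2)|\eta|^2$, which defines the critical angle.
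\end{example}

The next estimate is the basis of the paper. It is proved in the appendix.

\begin{proposition}\label{p:res}
Let $\gamma>0$, $F\in L^\infty(\R_+)$ and $G\in\C^N$. The problem
\[
U'=\A(\zeta)U+F\quad(x_d>0),\qquad i\varphi\,b\zeta-M^+U(0)=G
\]
has a unique solution $(U,\varphi)$ with $U$ bounded. With $C$ independent of $\zeta$,
\[
\sup_{x_d\ge0}|U|+|\zeta||\varphi|\le C\Big(\frac1\gamma\sup_{x_d\ge0}|F|+|G|\Big).
\]
\end{proposition}

Given $X\in\C^N$, solve this problem with $F=0$ and $G=-M^-X$, and set $\mathcal R(\zeta,x_d)X=(U(x_d),i\zeta\varphi)$. The matrix $\mathcal R$ is bounded. By continuity of $E_-$ and Assumption \ref{a:4}, it extends continuously to $\gamma=0$, $\zeta\ne0$. This extension is the transfer matrix of linear interaction analysis.

We also use the $L^2$ theory of the problem
\begin{equation}\label{e:lin}
\partial_d\dot W+\sum_{j=0}^{d-1}\tilde A_j(a)\,\partial_j\dot W=F\quad(\pm x_d>0),\qquad b\nabla\dot\phi-M^+\dot U+M^-\dot V=G\quad(x_d=0),
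\end{equation}
for $t\in\R$, where $a$ is a given function standing for $(W,\psi)$. We write $L^2_\gamma=e^{\gamma t}L^2$ and $H^s_\gamma=e^{\gamma t}H^s$.

\begin{theorem}[{\cite{Ma}, \cite[Chapter 3]{Me2}}]\label{t:maj}
There are $\delta_0,\gamma_0,C>0$ with the following property. Suppose that $\gamma>0$, $\|a\|_{L^\infty}\le\delta_0$ and $\|\nabla a\|_{L^\infty}\le\gamma/\gamma_0$. For $F,G\in L^2_\gamma$, problem \eqref{e:lin} has a unique solution with $\dot W\in L^2_\gamma$, $\dot W|_{x_d=0}\in L^2_\gamma$ and $\dot\phi\in H^1_\gamma$. It satisfies
\[
\gamma^{1/2}\|\dot W\|_{L^2_\gamma}+\|(\dot W|_{x_d=0},\nabla\dot\phi,\gamma\dot\phi)\|_{L^2_\gamma}\le C\big(\gamma^{-1/2}\|F\|_{L^2_\gamma}+\|G\|_{L^2_\gamma}\big).
\]
If $F$ and $G$ vanish for $t<t_*$, so does the solution.
\end{theorem}

The usual statement has $\|\nabla a\|_{L^\infty}\le1$ and $\gamma\ge\gamma_0$, and ours follows by a dilation. It also lets the boundary matrices depend on $a$. That is a perturbation of size $O(\delta_0)$, which the left hand side absorbs.

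When $a=0$ the theorem holds for all $\gamma>0$. If moreover $F=0$ for $x_d<0$, then $\dot V=0$ by Assumption \ref{a:1}. We call this the \emph{downstream problem}. The following lemma is also proved in the appendix.

\begin{lemma}\label{l:speed}
There is $c^*\ge c_*$ such that, if the data of the downstream problem are supported in $\{t\ge0,\ |x|\le R+c^*t\}$, so is the solution.
\end{lemma}

\section{Functional framework}

\subsection{Incident fields}

Fourier transforms are normalized by $h=\int e^{ix\cdot k}\hat h(k)\,dk$. We call $h$ \emph{admissible} if $\int|\hat h(k)|e^{|k|^{1/2}}dk<\infty$. Compactly supported Gevrey functions of order less than two are admissible. We assume that $\chi$ is admissible.

The field $w(x)=\int e^{ik\cdot x}dZ(k)$ takes values in $\R^N$ and is of one of two types.
\begin{itemize}
\item[(D)] $Z$ is a deterministic measure with $\int e^{|k|}d|Z|\le1$. We then set $\Lambda=1$.
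\item[(G)] $w$ is a centered stationary Gaussian field, whose spectral measure $d\mu=\E[dZ\,dZ^*]$ satisfies $\int e^{2|k|}d(\operatorname{tr}\mu)\le1$. We then set $\Lambda=\sqrt{\log L}$.
\end{itemize}
After a change of units, type (D) contains all analytic periodic fields, and type (G) contains all exponentially decaying spectra. No polarization is imposed: $w$ may mix vorticity, entropy and sound.

Cut a large ball of frequencies into small cells, symmetrically under $k\mapsto-k$, and freeze $k$ on each cell. This approximates $w$ by finite sums
\begin{equation}\label{e:fin}
w^\sharp(x)=\sum_{j=1}^m g_j\,a_j\operatorname{Re}(e_je^{ik_j\cdot x}),\qquad a_j>0,\quad e_j\in\C^N,\quad|e_j|=1.
\end{equation}
The convergence holds in $H^s_{\rm loc}$ for every $s$, and in mean square in case (G). Put $p_j=a_je^{|k_j|}$. In case (D) we have $g_j=1$ and $\sum p_j\le2$. In case (G) the $g_j$ are independent standard Gaussian variables and $\sum p_j^2\le4$. Indeed the variables $Z(Q)$ attached to different pairs $\pm Q$ of cells are independent, and each is a linear combination of at most $2N$ standard Gaussians. No constant below depends on $m$ or on the $k_j$.

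\subsection{Spaces of profiles}

Fix $T_0>0$ and let $T_1=T_0+1$. For $\alpha\in\mathbb N^m\setminus\{0\}$ we set
\[
\lambda_\alpha=\sum_j\alpha_j(1+|k_j|),\qquad\gamma_\alpha=\frac{\lambda_\alpha}{4T_1L},\qquad\omega_\alpha(\tau,k)=\max\Big(1,\frac{|\tau|}{c_*\lambda_\alpha},\frac{|k|}{\lambda_\alpha}\Big).
\]
For a function $V$ on $\R^{1+d}$ and a function $U$ on $\{x_d\ge0\}$, we define
\begin{align*}
\|V\|_{\alpha,J}&=\int\omega_\alpha(\tau,k)^J\,\big|\widehat{e^{-\gamma_\alpha t}V}(\tau,k)\big|\,d\tau\,dk,\\
\|U\|_{\alpha,J}&=\int\omega_\alpha(\tau,\eta,0)^J\sup_{x_d\ge0}\big|\widehat{e^{-\gamma_\alpha t}U}(\tau,\eta,x_d)\big|\,d\tau\,d\eta.
\end{align*}
In the second line the Fourier transform is tangential. A function of $z'$ can be regarded as being of either kind, and the two norms agree. In the first case its Fourier transform is a measure carried by $\xi=0$. Taking the trace on $x_d=0$ does not increase the norms.

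\begin{lemma}\label{l:norm}
For functions of the same kind, the following properties hold.
\begin{enumerate}
\item[i)] $\|fg\|_{\alpha+\alpha',J}\le\|f\|_{\alpha,J}\|g\|_{\alpha',J}$.
\item[ii)] $\|\partial_jf\|_{\alpha,J-1}\le C\lambda_\alpha\|f\|_{\alpha,J}$ for $j<d$, and also for $j=d$ if $f$ is of the first kind.
\item[iii)] $|f(z)|\le e^{\lambda_\alpha/4}\|f\|_{\alpha,0}$ for $t\le T_1L$.
\item[iv)] If $J\le\sqrt L$, then $\omega_\alpha(\theta+\theta')^J\le\omega_\alpha(\theta)^J\exp\big((L|\theta'|/\lambda_\alpha)^{1/2}\big)$ for $\theta,\theta'\in\R^{1+d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $\lambda_\alpha$ and $\gamma_\alpha$ are additive in $\alpha$, so $\omega_{\alpha+\alpha'}(\theta+\theta')\le\max(\omega_\alpha(\theta),\omega_{\alpha'}(\theta'))$. This gives i). Point ii) follows from $\gamma_\alpha+|\tau|+|k|\le C\lambda_\alpha\omega_\alpha$, and iii) from Fourier inversion. For iv), use $\omega_\alpha(\theta+\theta')\le\omega_\alpha(\theta)(1+|\theta'|/\lambda_\alpha)$ and $\log(1+x)\le\sqrt x$.
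\end{proof}

Let $s$ be the least integer larger than $d/2+2$, and let $s_1=s+2d+5$. Fix an integer $n_*$ with $n_*+s_1\le\sqrt L$. We work with series $f=\sum_{1\le|\alpha|\le n_*}X^\alpha f_\alpha$ in indeterminates $X_1,\dots,X_m$, modulo terms of degree larger than $n_*$. For $r\in\R_+^m$ we set
\[
\|f\|_r=\sum_\alpha r^\alpha\|f_\alpha\|_{\alpha,J_\alpha},\qquad J_\alpha=n_*+s_1-|\alpha|.
\]
By i), this is an algebra norm. Hence if $\Phi$ is analytic and vanishes to order $j$ at $0$, then $\|\Phi(f)\|_r\le C\|f\|_r^j$ whenever $\|f\|_r$ is small. The same is true with all the $J_\alpha$ replaced by $0$.

\section{Ansatz and main results}

We replace the initial datum of \eqref{e:sys} by $\sum_jX_jv_j$, where $v_j=\chi(x/L)\operatorname{Re}(e_je^{ik_j\cdot x})$, and we look for a formal solution $\W=\sum X^\alpha\W_\alpha$. The substitution $X_j=\epsilon a_jg_j$ will then give an approximate solution.

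Let $\W_\lin$ be the solution of \eqref{e:sys} linearized at $0$, with initial datum $\chi(x/L)w$.

\begin{theorem}\label{t:main}
Let Assumptions \ref{a:1} to \ref{a:4} hold, and fix $\chi$, $T_0>0$ and $B>0$. There are $c,C,L_0>0$ with the following property. Let $w$ be of type {\rm(D)} or {\rm(G)}, let $L\ge L_0$, and suppose that
\[
0<\epsilon L\Lambda\le c.
\]
In case {\rm(D)}, and in case {\rm(G)} on an event $\Omega_*$ of probability at least $1-L^{-B}$, problem \eqref{e:sys} has a solution $\W$ on $0\le t\le T_0L$, of class $C^1$ on each side, and
\[
\|\W\|_{W^{1,\infty}}\le C\epsilon\Lambda,\qquad\|\W-\epsilon\W_\lin\|_{W^{1,\infty}}\le C\epsilon^2\Lambda^2L.
\]
In case {\rm(G)} we also have $\|\W(z)-\epsilon\W_\lin(z)\|_{L^2(\Omega_*)}\le C\epsilon^2L$ at each point $z$.
\end{theorem}

The second result identifies the flow near the shock. We write $\zeta_l(k)=(\tau_l^-(k),\eta)$.

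\begin{theorem}\label{t:rib}
Fix a field of type {\rm(G)} with $\mu(\{0\})=0$. Fix $\bar t\in(0,T_0)$, $\bar y\in\R^{d-1}$ and $x_d\ge0$. Let $L\to\infty$ with $\epsilon L\Lambda\le c$, and let $z'=L(\bar t,\bar y)+O(1)$. Then the difference between $\epsilon^{-1}(U,\psi)(z',x_d)$ and
\begin{equation}\label{e:rib}
\sum_l\int\chi\big((\bar y,0)+\bar t\,\nabla\tau_l^-(k)\big)\,e^{i\zeta_l(k)\cdot z'}\,\mathcal R(\zeta_l(k),x_d)\,\pi_l^-(k)\,dZ(k)
\end{equation}
tends to zero in $L^2(\Omega_*)$.
\end{theorem}

In Example \ref{ex}, suppose that $w$ carries only vorticity and entropy, and that $\chi(\bar y,-v^-\bar t)=1$. Then \eqref{e:rib} is Ribner's Gaussian field, stationary in $z'$, with covariance $\int\mathcal R\,d\mu\,\mathcal R^*$ at each point. The amplification factors of \cite{R2} are computed from this integral.

\begin{proposition}[Optimality]\label{p:opt}
In Example \ref{ex}, suppose that $\chi=1$ on some ball. For each of the types {\rm(D)} and {\rm(G)} there are a field $w$ and a constant $C_*$ with the following property. If $\epsilon L\Lambda=C_*$ and $L$ is large, the gradient of the flow blows up before the time $T_0L$. In case {\rm(G)} this happens with probability tending to one.
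\end{proposition}

\section{Formal study}

\subsection{Cascade of equations for the profiles}

We solve for $V$ in the whole space and for $U$ in $x_d>0$. The interior equations can be written as
\begin{align*}
\partial_tV+A(\ub^-,\partial_x)V&=F^-:=\sum_{j=1}^dB_j(V,\psi)\,\partial_jV,\\
\partial_dU+\sum_{j=0}^{d-1}\tilde A_j(0)\,\partial_jU&=F^+:=\sum_{j=0}^{d-1}C_j(U,\psi)\,\partial_jU,
\end{align*}
where $B_j$ and $C_j$ are analytic and vanish at $0$. The coefficients $F^\pm_\alpha$ and $q(\W)_\alpha$ involve only terms of degree less than $|\alpha|$.

Choose $t_1\in(0,T_0)$ such that $c_*t_1$ is less than the distance from $\operatorname{supp}\chi$ to $\{x_d=0\}$. Choose an admissible $\vartheta\in C_c^\infty((0,\infty))$ equal to $1$ on $[t_1,T_1]$. Choose also $\vartheta_1$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$, such that $h(t)=e^{-t}\vartheta_1(t)$ is admissible. Let $v_\alpha=v_j$ if $X^\alpha=X_j$, and $v_\alpha=0$ if $|\alpha|\ge2$.

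We define the profiles by induction on $|\alpha|$. Let $P_\alpha$ be the solution of $\partial_tP_\alpha+A(\ub^-,\partial_x)P_\alpha=F^-_\alpha$ that vanishes in the far past, and set
\begin{equation}\label{e:V}
V_\alpha=P_\alpha+\vartheta_1(\gamma_\alpha t)\,e^{-tA(\ub^-,\partial_x)}\big(v_\alpha-P_\alpha|_{t=0}\big).
\end{equation}
Then let $(U_\alpha,\phi_\alpha)$ solve the downstream problem with data
\begin{equation}\label{e:G}
F^+_\alpha,\qquad G_\alpha=\vartheta(t/L)\,\big(q(\W)-M^-V\big)_\alpha\big|_{x_d=0},
\end{equation}
and put $\psi_\alpha=\nabla\phi_\alpha$. All the profiles are real, vanish for $t\le-4T_1L$, and belong to $H^\infty_\gamma$ for every $\gamma>0$. In particular their norms are finite.

\begin{lemma}\label{l:supp}
The series $\W$ is a formal solution for $0\le t\le T_1L$. On this interval the profiles are supported in $|x|\le RL$, where $R$ is a constant. For $0\le t\le t_1L$, the profiles $U_\alpha$ and $\phi_\alpha$ vanish, and $V_\alpha$ vanishes near $\{x_d\ge0\}$.
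\end{lemma}

\begin{proof}
For $t\ge0$, the function \eqref{e:V} solves the upstream equation with initial datum $v_\alpha$. Each term of $F^-_\alpha$ contains a factor $\partial_jV_{\alpha'}$. By induction, $V_\alpha(t)$ is therefore supported within distance $c_*t$ of $L\operatorname{supp}\chi$.

A second induction shows that $F^+_\alpha$, $G_\alpha$, $U_\alpha$ and $\phi_\alpha$ vanish for $t\le t_1L$. The factor multiplying $\vartheta$ in \eqref{e:G} vanishes for $0\le t\le t_1L$, so the cutoff has no effect on $[0,T_1L]$. The supports of $U_\alpha$ and $\phi_\alpha$ are given inductively by Lemma \ref{l:speed}.
\end{proof}

\subsection{Estimates without loss of derivatives}

\begin{proposition}\label{p:alg}
There are $\delta_1,C>0$ such that $\|\W\|_r\le C\sum r_j$ whenever $\sum r_j\le\delta_1/L$.
\end{proposition}

\begin{proof}
Let $\mathcal N=\|\W\|_r$, and suppose first that $\mathcal N$ is small. If $\alpha=\alpha'+\alpha''$ with $\alpha',\alpha''\ne0$, then $J_\alpha\le J_{\alpha''}-1$ and $\lambda_{\alpha''}\le\lambda_\alpha$. Points i) and ii) of Lemma \ref{l:norm} give
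\[
\|f\,\partial_jg\|_{\alpha,J_\alpha}\le C\lambda_\alpha\|f\|_{\alpha',J_{\alpha'}}\|g\|_{\alpha'',J_{\alpha''}}.
\]
Since $\lambda_\alpha/\gamma_\alpha=4T_1L$, we obtain
\begin{equation}\label{e:F}
\sum_\alpha r^\alpha\gamma_\alpha^{-1}\|F^\pm_\alpha\|_{\alpha,J_\alpha}\le CL\mathcal N^2.
\end{equation}

\emph{Upstream profiles.} The inverse of $\gamma+i\tau+iA(\ub^-,k)$ has norm at most $C/\gamma$. Hence $\|P_\alpha\|_{\alpha,J_\alpha}\le C\gamma_\alpha^{-1}\|F^-_\alpha\|_{\alpha,J_\alpha}$.

For a function $v$ of $x$, let $[v]=\int\omega_\alpha(0,k)^{J_\alpha}|\hat v(k)|\,dk$. We have $[P_\alpha|_{t=0}]\le\|P_\alpha\|_{\alpha,J_\alpha}$. We also have $[v_\alpha]\le C$, by iv), the admissibility of $\chi$, and $\omega_\alpha(0,\pm k_j)=1$ when $X^\alpha=X_j$.

The Fourier transform of $e^{-\gamma_\alpha t}\vartheta_1(\gamma_\alpha t)e^{-tA(\ub^-,\partial_x)}v$ is
\[
\sum_l\gamma_\alpha^{-1}\,\hat h\Big(\frac{\tau-\tau_l^-(k)}{\gamma_\alpha}\Big)\,\pi_l^-(k)\,\hat v(k).
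\]
By the choice of $c_*$ we have $\omega_\alpha(\tau_l^-(k),k)=\omega_\alpha(0,k)$. Moreover $L\gamma_\alpha\le\lambda_\alpha$. So iv) bounds the norm of the last term of \eqref{e:V} by $C[v_\alpha-P_\alpha|_{t=0}]$. With \eqref{e:F}, this gives
\[
\|V\|_r\le C\sum r_j+CL\mathcal N^2.
\]

\emph{Downstream profiles.} By iv), multiplication by $\vartheta(t/L)$ is bounded for our norms. Therefore $\|G\|_r\le C\|V\|_r+C\mathcal N^2$. We apply Proposition \ref{p:res} at each frequency $(\tau-i\gamma_\alpha,\eta)$ and integrate against $\omega_\alpha^{J_\alpha}$. Using \eqref{e:F} again, we find
\[
\|U\|_r+\|\psi\|_r\le CL\mathcal N^2+C\|G\|_r.
\]

Altogether $\mathcal N\le C\sum r_j+CL\mathcal N^2$ as long as $\mathcal N$ is small. Now $\mathcal N$ is a polynomial in $r$ that vanishes at $0$. The result follows by continuity along the segment $[0,r]$.
\end{proof}

\begin{proposition}\label{p:coef}
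There is $C_1$ such that, for $n=|\alpha|\le n_*$, $|\beta|\le s_1$ and $t\le T_1L$,
\[
|\partial_z^\beta\W_\alpha(z)|\le C_1^nL^{n-1}\,\frac{n!}{\alpha!}\,\prod_je^{\alpha_j|k_j|}.
\]
\end{proposition}

\begin{proof}
Let $\sum r_j=\delta_1/L$. Consider the algebra norm
\[
\|f\|'=\sum_\alpha r^\alpha e^{-\lambda_\alpha/4}\|f_\alpha\|_{\alpha,0}.
\]
We have $J_\alpha\ge s_1$ and $\lambda^{s_1}\le Ce^{\lambda/4}$. By Proposition \ref{p:alg} and ii), the tangential derivatives of $\W$ and all derivatives of $V$ satisfy $\|\cdot\|'\le C/L$ up to order $s_1$.

By the first line of \eqref{e:sys}, any other derivative of $U$ of order at most $s_1$ is a finite sum of products. Each product consists of an analytic function of $(U,\psi)$ and at least one of the preceding tangential derivatives. It therefore satisfies the same bound.

By iii) we deduce $|\partial^\beta\W_\alpha(z)|\le CL^{-1}r^{-\alpha}e^{\lambda_\alpha/2}$. It remains to choose $r_j=\delta_1\alpha_j/(nL)$ and to use $n^n\le e^nn!$ and $\alpha^\alpha\ge\alpha!$.
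\end{proof}

\section{Construction of the exact solution}

We now take $A_*=B+2d+10$, $n_*=\lceil A_*\log L\rceil$ and $s_2=s_1-d-1$. The number $L$ is always assumed large enough.

\subsection{Size of the homogeneous terms}

Let $\W_n=\sum_{|\alpha|=n}(ag)^\alpha\W_\alpha$, where $ag=(a_jg_j)_j$. The term $\W_1$ is the linear solution associated with $w^\sharp$.

\begin{lemma}\label{l:hom}
There is $C_2$ such that, for $0\le t\le T_1L$,
\begin{equation}\label{e:hom}
\|\W_n\|_{W^{s_2,\infty}}\le(C_2\Lambda)^nL^{n-1},\qquad1\le n\le n_*.
\end{equation}
In case {\rm(G)} this holds with probability at least $1-L^{-B}/2$, and for every even integer $\nu\ge2$,
\begin{equation}\label{e:mom}
\big(\E|\partial^\beta\W_n(z)|^\nu\big)^{1/\nu}\le C^nL^{n-1}(n\nu)^{n/2},\qquad|\beta|\le s_1.
\end{equation}
\end{lemma}

\begin{proof}
By Proposition \ref{p:coef}, each component of $\partial^\beta\W_n(z)$ is a real polynomial in $g$. Its coefficients are bounded in modulus by those of $C_1^nL^{n-1}(\sum p_jg_j)^n$. This proves \eqref{e:hom} in case (D).

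In case (G), every monomial in $g$ has a nonnegative expectation. Expanding the $\nu$-th power, we see that the $\nu$-th moment of the polynomial is at most that of its majorant. Since $\sum p_jg_j$ is Gaussian with variance at most $4$, we get \eqref{e:mom}.

By Lemma \ref{l:supp}, the support of $\W_n$ is covered by $CL^{d+1}$ unit cubes. On each of them $W^{d+1,1}\subset L^\infty$, and the $L^1$ norm is at most the $L^\nu$ norm. Hence
\[
\E\|\W_n\|^\nu_{W^{s_2,\infty}}\le CL^{d+1}\big(C^nL^{n-1}(n\nu)^{n/2}\big)^\nu.
\]
Let $\nu$ be the least even integer with $n\nu\ge n_*$, so that $n\nu\le3n_*$. By Markov's inequality, the probability that $\|\W_n\|_{W^{s_2,\infty}}$ exceeds $(eC)^nL^{n-1}(3n_*)^{n/2}$ is at most $CL^{d+1}e^{-n\nu}\le CL^{d+1-A_*}$. We conclude by summing over $n\le n_*$.
\end{proof}

\subsection{The approximate solution}

Assume \eqref{e:hom} and put $\kappa=C_2\epsilon L\Lambda$. We choose $c$ so that $\kappa\le1/6$. The function $\W^a=\sum_{n\le n_*}\epsilon^n\W_n$ satisfies
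\begin{equation}\label{e:app}
\|\W^a\|_{W^{s_2,\infty}}\le2\kappa/L,\qquad\|\W^a-\epsilon\W_1\|_{W^{s_2,\infty}}\le2\kappa^2/L.
\end{equation}

Substitute $\sum_{n\le n_*}(\varrho\epsilon)^n\W_n$ into the interior equations and the jump condition. The residuals are holomorphic in $|\varrho|\le1/(2\kappa)$ with values in $W^{s_2-1,\infty}$, and they are bounded by $C$ there. By Lemma \ref{l:supp} they are $O(\varrho^{n_*+1})$. The Schwarz lemma, at $\varrho=1$, bounds the residuals of $\W^a$ in $W^{s_2-1,\infty}$ by
\begin{equation}\label{e:resid}
C(2\kappa)^{n_*+1}\le C\kappa^2L^{-A_*}.
\end{equation}

\subsection{Correction of an approximate solution}

\begin{proposition}\label{p:stab}
Fix $R>0$ and $t_0\in(0,T_0)$, and let $L$ be large. Let $\W^b=(W^b,\nabla\phi^b)$ be smooth for $0\le t\le T_1L$ and supported in $|x|\le RL$, with $\|\W^b\|_{W^{s+1,\infty}}\le1/L$. Suppose that its residuals $F^b$ and $G^b$ in the first two lines of \eqref{e:sys} vanish for $t\le t_0L$, and have $W^{s,\infty}$ norm at most $\delta\le L^{-d-8}$. Then these two lines have a $C^1$ solution $\W$ on $[0,T_0L]$ such that $\W=\W^b$ for $t\le t_0L$ and $\|\W-\W^b\|_{W^{1,\infty}}\le L^{d+4}\delta$.
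\end{proposition}

\begin{proof}
Let $\vartheta_2$ be a smooth function of $t/L$, supported in $0<t<T_1L$ and equal to $1$ on $[t_0L,T_0L]$. Let $\gamma=\gamma_1/L$, where $\gamma_1\ge1$ will be fixed below. For fixed $x_d$ put $|f|_j=\sum_{|\beta|\le j}\|e^{-\gamma t}\partial_{z'}^\beta f\|_{L^2(\R^d)}$, and let $\|f\|_j$ be the $L^2$ norm of $|f|_j$ in $x_d$. For $\dot\W=(\dot W,\dot\psi)$ with $\dot\psi=\nabla\dot\phi$, let
\[
N_j(\dot\W)=\gamma^{1/2}\|\dot W\|_j+|(\dot W|_{x_d=0},\dot\psi)|_j.
\]
Let $\mathcal K$ be the set of $\dot\W$ that vanish for $t\le t_0L$ and satisfy
\[
N_s(\dot\W)\le L^{d+2}\delta,\qquad\sup_{x_d}|\dot W|_{s-1}+\|e^{-\gamma t}\partial_d\dot W\|_{L^\infty}\le L^{d+3}\delta.
\]
Given $\dot\W\in\mathcal K$, put $a_0=\vartheta_2\W^b$ and $a=a_0+\vartheta_2\dot\W$. Since $H^{s-1}(\R^d)\subset W^{1,\infty}$, we have $\|a\|_{W^{1,\infty}}\le C/L$. Theorem \ref{t:maj} therefore applies if $\gamma_1$ is large. Let $\dot\W'$ be the solution of \eqref{e:lin} with
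\[
F=-\vartheta_2F^b-\vartheta_2\sum_j\big(\tilde A_j(a)-\tilde A_j(a_0)\big)\partial_jW^b,\qquad G=-\vartheta_2G^b+q(a)-q(a_0).
\]
If $\dot\W'=\dot\W$, then $\W^b+\dot\W$ is the required solution.

In the following estimates $C$ does not depend on $\gamma_1$, and $o(1)$ refers to $L\to\infty$ with $\gamma_1$ fixed. On the support of $\vartheta_2$, the weight $e^{-\gamma t}$ is comparable to $1$ with constants depending only on $\gamma_1$.

\emph{Source terms.} The function $\partial_jW^b$ is $O(1/L)$ with $s$ derivatives, and it is supported in $|x_d|\le RL$. The part of $F$ that is linear in $\dot\W$ is thus bounded by $CL^{-1}(\|\dot W\|_s+L^{1/2}|\dot\psi|_s)$. The linear part of $G$ is bounded by $CL^{-1}N_s(\dot\W)$. By Moser's inequalities in $z'$, the nonlinear parts carry an extra factor $O(L^{d+3}\delta)$. Hence
\[
\gamma^{-1/2}\|F\|_s+|G|_s\le CL^{d/2+1}\delta+\big(C\gamma_1^{-1/2}+o(1)\big)N_s(\dot\W).
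\]

\emph{Uniform bound in $x_d$.} The matrices $\tilde A_j(a)$ are bounded multipliers for $|\cdot|_{s-1}$, uniformly in $x_d$. The equation then gives $\|\partial_d\dot W'\|_{s-1}\le C\|\dot W'\|_s+\|F\|_{s-1}$. We use the Sobolev inequality in $x_d$, and then the equation once more, to get
\begin{equation}\label{e:sup}
\sup_{x_d}|\dot W'|_{s-1}+\|e^{-\gamma t}\partial_d\dot W'\|_{L^\infty}\le CL^{1/2}\big(N_s(\dot\W')+L^{d+2}\delta\big).
\end{equation}

\emph{Commutators.} We apply tangential derivatives of order at most $s$ to \eqref{e:lin}, which is justified by difference quotients. They commute with $\partial_d$ and with the boundary operator. Their commutator with $\tilde A_j(a_0)\partial_j$ is bounded in $L^2_\gamma$ by $CL^{-1}\|\dot W'\|_s$.

For fixed $x_d$, the commutator with $(\tilde A_j(a)-\tilde A_j(a_0))\partial_j$ is bounded by a constant depending on $\gamma_1$ times
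\[
(|\dot W|_s+|\dot\psi|_s)\,|\dot W'|_{s-1}+(|\dot W|_{s-1}+|\dot\psi|_{s-1})\,|\dot W'|_s.
\]
By \eqref{e:sup} and the definition of $\mathcal K$, its $L^2$ norm in $x_d$ is $O(L^{d+4}\delta)\,(N_s(\dot\W')+L^{d+2}\delta)$. Recall that $L^{d+4}\delta\le L^{-4}$.

Theorem \ref{t:maj} now yields
\[
N_s(\dot\W')\le CL^{d/2+1}\delta+\big(C\gamma_1^{-1/2}+o(1)\big)\big(N_s(\dot\W')+L^{d+2}\delta\big).
\]
We fix $\gamma_1$ large and then take $L$ large. With \eqref{e:sup}, this shows that $\dot\W'\in\mathcal K$.

\emph{Contraction in low norm.} Let $\dot\W_1,\dot\W_2\in\mathcal K$. The difference of their images solves \eqref{e:lin} with coefficient $a_1$ and with data
\[
-\sum_j\big(\tilde A_j(a_1)-\tilde A_j(a_2)\big)\big(\vartheta_2\partial_jW^b+\partial_j\dot W_2'\big),\qquad q(a_1)-q(a_2).
\]
The factor $\vartheta_2\partial_jW^b+\partial_j\dot W_2'$ is $O(L^{-1})$ in $L^\infty$ and $O(L^{-1/2})$ in $L^2_{x_d}L^\infty_{z'}$ on the support of $\vartheta_2$. The map is therefore Lipschitz for $N_0$, with constant $C\gamma_1^{-1/2}+o(1)\le1/2$. The iterates of $0$ converge, and the limit keeps the bounds defining $\mathcal K$. It is of class $C^1$ by Sobolev embedding and the equation.
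\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

Fix $\epsilon$ and $L$. We choose the sum \eqref{e:fin} so close to $w$ that
\[
\epsilon\|\chi(x/L)(w-w^\sharp)\|_{H^{s_2}}+\epsilon\|\W_\lin-\W_1\|_{W^{1,\infty}}\le\kappa^2L^{-A_*}.
\]
This is possible because the linear solution depends continuously on its datum. In case (G) we require this with probability at least $1-L^{-B}/2$, and $\Omega_*$ is the event on which \eqref{e:hom} holds as well.

For $0\le t\le t_1L$ we have $\psi^a=0$, so $V^a$ is an approximate solution of the Cauchy problem in $\R^d$. Let $V^e$ be the exact solution of that problem with datum $\epsilon\chi(x/L)w$. The derivatives of $V^a$ are $O(1/L)$. As long as $\|V^e-V^a\|_{H^{s_2-1}}\le1/L$, the classical energy estimate for symmetric systems and \eqref{e:resid} give
\[
\|(V^e-V^a)(t)\|_{H^{s_2-1}}\le Ce^{Ct/L}L^{d/2+1}\kappa^2L^{-A_*}.
\]
Hence $V^e$ exists up to $t_1L$ and satisfies this bound. By the equation, the same bound holds in $W^{s+1,\infty}$ with respect to $(t,x)$. By finite speed of propagation, $V^e$ vanishes near $\{x_d\ge0\}$. Thus $(V^e,0,0)$ solves \eqref{e:sys} up to the time $t_1L$.

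Let $\vartheta_3$ be a smooth function of $t/L$, equal to $0$ for $t\le t_1L/2$ and to $1$ for $t\ge t_1L$. Define $\W^b$ by replacing $V^a$ with $\vartheta_3V^a+(1-\vartheta_3)V^e$ in $\W^a$. Proposition \ref{p:stab} applies with $t_0=t_1/2$ and $\delta=\kappa^2L^{d+2-A_*}$. It gives a solution of \eqref{e:sys} such that
\[
\|\W-\W^a\|_{W^{1,\infty}}\le\kappa^2L^{-2}.
\]
With \eqref{e:app}, this proves the two uniform bounds.

In case (G), inequality \eqref{e:mom} with $\nu=2$ gives
\[
\|\W^a(z)-\epsilon\W_1(z)\|_{L^2}\le C\epsilon^2L\sum_{n=2}^{n_*}n\,\big(C\epsilon L\sqrt{n_*}\big)^{n-2}\le C\epsilon^2L,
\]
provided that $c$ is small. Since $\kappa^2L^{-2}\le C\epsilon^2L$, the last assertion follows.\qed

\subsection{Proof of Theorem \ref{t:rib}}

We have $\epsilon L\to0$. By the last assertion of Theorem \ref{t:main}, it suffices to consider $\W_\lin$.

Let $V$ be the free upstream wave with datum $\chi(x/L)e^{ik\cdot x}e$, where $e\in\C^N$, and let $g$ be its trace on $x_d=0$. Since $A_d(\ub^-)$ is positive with respect to the symmetrizer, the energy of $V$ in any half-space $\{x_d>\text{const}\}$ is nondecreasing. Hence $g=0$ for $t\le0$.

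The same positivity gives $\partial_\xi\tau_l^-<0$. So each $\zeta_l$ is a local diffeomorphism away from $0$, and $\hat g\in L^1$. As $\gamma\to0$, the Fourier transform of $e^{-\gamma t}g=e^{-\gamma|t|}g$ tends to $\hat g$ in $L^1$. The matrix $\mathcal R$ is bounded, and it is continuous for $\zeta\ne0$. We may therefore let $\gamma\to0$ in the Fourier--Laplace formula for the downstream solution. We obtain $(U,\psi)(z)=K_L(k)e$, where
\[
K_L(k)=\sum_l\int\hat\chi(\theta)\,e^{i\zeta_l(k+\theta/L)\cdot z'}\,\mathcal R\big(\zeta_l(k+\theta/L),x_d\big)\,\pi_l^-(k+\theta/L)\,d\theta.
\]
By linearity, the downstream part of $\W_\lin(z)$ is $\int K_L\,dZ$.

For $k\ne0$ we have $\zeta_l(k)\ne0$, and
\[
\zeta_l(k+\theta/L)\cdot z'=\zeta_l(k)\cdot z'+\theta\cdot\big((\bar y,0)+\bar t\,\nabla\tau_l^-(k)\big)+o(1).
\]
The difference between $K_L(k)$ and the integrand of \eqref{e:rib} is thus bounded and tends to zero for each $k\ne0$. By dominated convergence it tends to zero in $L^2(\operatorname{tr}\mu)$, which proves the theorem.\qed

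\subsection{Proof of Proposition \ref{p:opt}}

Take $w=h(x_d)\,(1,\mathbf e_d,0)$, where $\mathbf e_d$ is the normal unit vector and $h$ is a scalar function. Let $\chi=1$ on the ball of center $x_*$ and radius $2\rho$, and put $t_2=\min(t_1,\rho/(2c_*))$. The amplitude $\epsilon\sup|\chi(x/L)w|$ will tend to zero, in probability in case (G).

For $t\le t_2L$, a $C^1$ solution coincides in the cone $|x-Lx_*|\le2\rho L-c_*t$ with the simple wave $\ub^-+\epsilon H(t,x_d)(1,\mathbf e_d,0)$, where
\[
\partial_tH+\Big(v^-+\mathsf c^-+\frac{\Gamma+1}2\,\epsilon H\Big)\partial_dH=0,\qquad H|_{t=0}=h.
\]
Let $m_L$ be the maximum of $-h'$ on $|x_d-Lx_{*,d}|\le\rho L/2$. Along the corresponding characteristic, $\partial_dH$ blows up at the time $2/((\Gamma+1)\epsilon m_L)$. This characteristic stays in the cone up to the time $t_2L$. It is therefore enough to have $m_L\ge c'\Lambda$ for some $c'>0$, and then to take $C_*$ large.

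In case (D), take for $h$ a small multiple of $\cos x_d$. In case (G), let $h'$ have a small constant spectral density on $1\le|\xi|\le2$. Its covariance is a multiple of $(\sin2x-\sin x)/x$. Its values at the points of $\pi\mathbb Z$ are thus independent, and $m_L\ge c'\sqrt{\log L}$ with probability tending to one.\qed

\subsection{Conclusion and perspectives}

For exponentially decaying spectra, the shock survives and linear interaction analysis holds in the largest range allowed by the steepening of sound. Glancing modes do not reduce this range. Assumption \ref{a:3} is used only in Proposition \ref{p:res}, and the examples of \cite{W3} indicate that some such assumption is needed.

Three questions are left open. Our proof uses the exponential decay of the spectrum, and we do not know whether the same range holds for spectra that decay like a power. The constants are not claimed to be uniform as the strength of the shock tends to zero. Finally, the examples of Proposition \ref{p:opt} are acoustic, and a purely vortical field might allow a longer existence time, although not a longer linear regime in general.

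\appendix
\section{Additional proofs}

\subsection{Proof of Proposition \ref{p:res}}

Let $\Pi_-$ and $\Pi_+$ be the stable and unstable spectral projectors of $\A(\zeta)$. Put $\mathcal G(x)=e^{x\A}\Pi_-$ for $x>0$ and $\mathcal G(x)=-e^{x\A}\Pi_+$ for $x<0$. We claim that
\begin{equation}\label{e:green}
\int_\R|\mathcal G(x)|\,dx\le\frac C\gamma,\qquad|e^{x\A(\zeta)}Y|\le C|Y|\quad\text{for }x\ge0,\ Y\in E_-(\zeta).
\end{equation}
The second bound corresponds to the bound on the projectors in \cite{W1,Ki}.

Assume \eqref{e:green}. The bounded solutions of the differential equation are
\[
U(x)=\int_0^\infty\mathcal G(x-x')F(x')\,dx'+e^{x\A}Y,\qquad Y\in E_-(\zeta).
\]
The first term is at most $C\gamma^{-1}\sup|F|$. By Assumption \ref{a:4} and since $\dim E_-=N-1$, the boundary condition determines $(Y,\varphi)$ uniquely, with the required bound. This proves the proposition.

By homogeneity and compactness, it suffices to prove \eqref{e:green} for $\zeta$ near a point $\underline\zeta$ of the unit sphere. Group the eigenvalues $i\xi$ of $\A(\zeta)$ according to their limits $i\underline\xi$ at $\underline\zeta$. The spectral projector of each group is bounded near $\underline\zeta$, so the groups can be treated separately. If $\underline\xi$ is not real, the group contributes uniformly decaying exponentials.

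Suppose that $\underline\xi$ is real. Then $\underline\zeta=(\underline\tau,\underline\eta)$ is real, $(\underline\eta,\underline\xi)\ne0$, and $\underline\tau=\tau_l^+(\underline\eta,\underline\xi)$ for exactly one $l$. By Assumption \ref{a:3} and the Weierstrass preparation theorem, near $(\underline\zeta,\underline\xi)$ we have
\[
\sigma-\tau_l^+(\eta,\xi)=e(\zeta,\xi)\,P(\zeta,\xi),
\]
where $e$ does not vanish and $P$ is a monic polynomial in $\xi$ of degree one or two. For real $\xi$ near $\underline\xi$, the left hand side has imaginary part $-\gamma$. Hence
\begin{equation}\label{e:P}
|P(\zeta,\xi)|\ge\gamma/C.
\end{equation}
Moreover
\[
(\xi+i\A(\zeta))^{-1}=\sum_{l'}\frac{\pi_{l'}^+(\eta,\xi)}{\sigma-\tau_{l'}^+(\eta,\xi)}\,A_d(\ub^+)=\frac{H(\zeta,\xi)}{P(\zeta,\xi)},
\]
with $H$ bounded and holomorphic near $\underline\xi$.

If $P$ has degree one, its root $\xi_1$ satisfies $|\operatorname{Im}\xi_1|\ge\gamma/C$, by \eqref{e:P} at $\xi=\operatorname{Re}\xi_1$. The eigenvalue $i\xi_1$ is semisimple and its projector is bounded. Both bounds in \eqref{e:green} follow for this group.

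Suppose that $P$ has degree two. For $\zeta=(\underline\tau-i\gamma,\underline\eta)$, its roots are $\underline\xi\pm(-2i\gamma/\partial_\xi^2\tau_l^+)^{1/2}+O(\gamma)$. They lie on opposite sides of the real axis. By \eqref{e:P} and connectedness, this remains true for all nearby $\zeta$ with $\gamma>0$. Call the roots $\xi_\pm$, with $\pm\operatorname{Im}\xi_\pm>0$. They are simple poles of the resolvent, so the eigenvalues $i\xi_\pm$ are semisimple, and their projectors have norm at most $C/|\xi_+-\xi_-|$.

The stable part of the group is the eigenspace of the single eigenvalue $i\xi_+$. This gives the second bound in \eqref{e:green}. For the first, we apply \eqref{e:P} at $\xi=\operatorname{Re}\xi_\pm$ and find
\[
\gamma/C\le|\operatorname{Im}\xi_\pm|\,|\operatorname{Re}\xi_\pm-\xi_\mp|\le|\operatorname{Im}\xi_\pm|\,|\xi_+-\xi_-|.
\]
The contribution of $\xi_\pm$ to $\int|\mathcal G|$ is at most $C/(|\xi_+-\xi_-|\,|\operatorname{Im}\xi_\pm|)$, hence at most $C/\gamma$.\qed

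\subsection{Proof of Lemma \ref{l:speed}}

By causality we may assume that $F$ and $G$ vanish for large $t$. Let $\rho(x)=\min((|x|-R)_+,R')/c^*$, where $R'>0$ is arbitrary. The pair $e^{\gamma\rho}(\dot U,\dot\phi)$ solves the downstream problem with data $e^{\gamma\rho}(F,G)$, up to commutators. These are bounded pointwise by $(C\gamma/c^*)e^{\gamma\rho}|\dot U|$ in the interior and by $(C\gamma/c^*)e^{\gamma\rho}|\dot\phi|$ on the boundary. If $c^*$ is large, they are absorbed in the estimate of Theorem \ref{t:maj}.

On the support of the data we have $\rho\le t$. Therefore the $L^2$ norms of $e^{\gamma(\rho-t)}\dot U$ and $e^{\gamma(\rho-t)}\dot\phi$ stay bounded as $\gamma\to\infty$. The solution must vanish where $\rho>t$, and we conclude by letting $R'\to\infty$.\qed

\end{document}
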